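\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
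\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title[Finitely generated groups of algebraic transformations]{Finitely generated groups of algebraic birational transformations are bounded in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a variety of any dimension over a field of characteristic zero. We prove that a finitely generated subgroup of $\Bir(X)$ has bounded degree as soon as each of its cyclic subgroups does. This was known for surfaces. We also solve the Burnside problem for $\Bir(X)$ and obtain a Jordan--Schur theorem for the Cremona groups of all ranks.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a geometrically irreducible variety of dimension $n$ over a field $k$, and let $\Bir(X)$ be its group of birational transformations. For $X=\p^n$ this is the Cremona group $\Cr_n(k)$. We can take $X$ normal and projective, with hyperplane class $H$, and define the \emph{degree} of $g\in\Bir(X)$ as $g^*H\cdot H^{n-1}$. A subset of $\Bir(X)$ is \emph{bounded} if the degree is bounded on it, and $g$ is \emph{algebraic} if the group $\langle g\rangle$ is bounded. These notions do not depend on the model or on $H$, and they are not affected by extending $k$.

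The transformations $(x,y)\mapsto(x,y+R(x))$ with $R\in k(x)$ form an unbounded group of algebraic elements. Favre \cite[Question~1]{Fav} asked whether such a subgroup of $\Cr_2(k)$ can be finitely generated. Building on work of Cantat \cite{Can}, Lonjou, Przytycki and Urech \cite{LPU} showed that it cannot, and they proved the same for all surfaces over all fields. Their argument starts from the action of $\Cr_2(k)$ on an infinite dimensional hyperbolic space, which is special to dimension two. We remove the restriction on the dimension in characteristic zero.

\begin{theorem}\label{thm:main}
Let $X$ be a geometrically irreducible variety over a field of characteristic zero. If all the elements of a finitely generated subgroup $G<\Bir(X)$ are algebraic, then $G$ is bounded.
\end{theorem}

To our knowledge, this is new even for groups of polynomial automorphisms of~$\C^3$. The closest results in higher dimension concern affine varieties. Perepechko and Regeta \cite{PR} showed that if the whole neutral component of the automorphism group consists of algebraic elements, then it is a direct limit of algebraic groups. Belabbas \cite{Bel} proved an infinitesimal statement: a finitely generated Lie algebra of locally finite derivations is finite dimensional.

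\begin{remark}
The hypothesis of Theorem~\ref{thm:main} cannot be restricted to words of length at most some $m$ fixed in advance. Let $\sigma$ be the shift $x\mapsto x+1$ of $k(x)$, and let $u=\prod_{j=1}^m(\sigma^j-1)(1/x)$. The maps $(x+1,y)$ and $(x,y+u)$ generate the unbounded group of all $(x+j,y+R(\sigma)u)$ with $j\in\Z$ and $R\in\Z[\sigma^{\pm1}]$. Such an element is algebraic if $j=0$, and it is conjugate to a translation if $0<|j|\leq m$.
\end{remark}

We prove Theorem~\ref{thm:main} by induction on $n$, and the main difficulty is to find a $G$-invariant fibration. For a suitable prime $p$, each $g\in G$ has a $p$-adic logarithm $v_g$, which is a rational vector field. We show that if a linear combination of the $v_g$ vanishes to second order at one very general point, then its linear part is nilpotent at each of its very general zeros (Proposition~\ref{prop:nil}). Engel's theorem then yields an invariant fibration $X\dashrightarrow B$ with $\dim B<n$, such that the $v_g$ span a finite dimensional space over $k(B)$. We bound the action of $G$ on this space using a fixed-point theorem, and what remains is a central extension. The use of $p$-adic flows to study birational actions is inspired by Cantat and Xie \cite{CX}.

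\subsection{Applications}
Bounded groups can be regularized, so we obtain the following. An automorphism of an affine variety $X$ is \emph{locally finite} if its orbits in $k[X]$ span finite dimensional spaces.

\begin{corollary}\label{cor:reg}
Let $X$ be an irreducible variety over an algebraically closed field of characteristic zero, and let $G<\Bir(X)$ be finitely generated.
\begin{enumerate}
\item If all the elements of $G$ are algebraic, then $G$ lies in an algebraic group of automorphisms of a projective variety birational to $X$.
\item If $X$ is affine and $G$ consists of locally finite automorphisms, then $G$ lies in a linear algebraic group acting regularly on $X$.
\end{enumerate}
\end{corollary}

Elements of finite order are algebraic, so Theorem~\ref{thm:main} contains the Burnside problem for $\Bir(X)$. That problem was solved by Bass and Lubotzky for regular automorphisms \cite{BL}, and by Cantat for surfaces \cite{Can}. We treat it first, in the following stronger form. It extends from finite groups to torsion groups a theorem of Prokhorov and Shramov \cite{PS14}, on which its proof relies.

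\begin{theorem}\label{thm:torsion}
Let $L$ be a finitely generated field of characteristic zero. Then every torsion subgroup of $\Aut(L)$ is finite.
\end{theorem}

\begin{corollary}\label{cor:JS}
For each $n$ there is $J(n)$ such that, for every field $k$ of characteristic zero, every torsion subgroup of $\Cr_n(k)$ has a normal abelian subgroup of index at most $J(n)$.
\end{corollary}

Characteristic zero is essential to our proofs. We do not recover the positive characteristic case of \cite{LPU}, and we leave the following open.

\begin{question}
Does Theorem~\ref{thm:main} hold in positive characteristic for $n\geq3$? In particular, is every finitely generated torsion subgroup of $\Cr_n(\mathbb F_p)$ finite?
\end{question}

\subsection{Actions on restricted products}
Let $\{(\Lambda_q,x_q)\}_{q\in P}$ be a family of pointed sets. Its \emph{restricted product} $\bigoplus_{q\in P}(\Lambda_q,x_q)$ consists of the $z\in\prod_q\Lambda_q$ with $z_q=x_q$ for all but finitely many $q$. We say that a group $G$ \emph{acts on the family} if it acts on $P$ and on $\bigsqcup_q\Lambda_q$, with $g\Lambda_q=\Lambda_{gq}$, and each $g$ satisfies $gx_q=x_{gq}$ for all but finitely many $q$. Then $G$ acts on the restricted product.

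The main step of \cite{LPU} is a fixed-point theorem for such actions, called decency there, when $G$ acts on $P=\p^1(k)$ through $\PGL_2(k)$. We need a version for all algebraic groups.

\begin{theorem}\label{thm:decent}
Let $\bG$ be an algebraic group over an algebraically closed field $k$ of characteristic zero, and let $\bG(k)$ act on a set $P$ with Zariski closed stabilisers. Let $G$ be a finitely generated group acting on a family $\{(\Lambda_q,x_q)\}_{q\in P}$, where the action on $P$ comes from a homomorphism $G\to\bG(k)$. Let $P_\infty\subset P$ be the union of the infinite $G$-orbits. If each element of $G$ fixes a point of $\bigoplus_{q\in P_\infty}(\Lambda_q,x_q)$, then so does $G$.
\end{theorem}

Theorem~\ref{thm:torsion} is proved in Section~\ref{sec:torsion}, Theorem~\ref{thm:decent} in Section~\ref{sec:lattices}, Theorem~\ref{thm:main} in Section~\ref{sec:main}, and the corollaries in Section~\ref{sec:cor}.

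\section{Preliminaries}

Unless stated otherwise, $k$ is algebraically closed of characteristic zero and varieties are irreducible. We write $L=k(X)$. The group $\Bir(X)$ acts on $L$ by $g\phi=\phi\circ g^{-1}$, and similarly on rational tensor fields.

\subsection{Bounded sets of functions}
A subset $\Sigma\subset L$ is \emph{bounded} if there is a finite dimensional $k$-subspace $W\subset L$ such that each element of $\Sigma$ is a quotient of two elements of $W$. A set of vectors or matrices is bounded if the set of their entries is. Sums, products and quotients of bounded sets are bounded, and so is the image of a bounded set under a $k$-derivation.

\begin{lemma}\label{lem:poles}
Let $X\subset\p^N$ be normal and projective. A subset of $L$ is bounded if and only if the polar divisors of its elements have bounded degree. A subset $\Gamma\subset\Bir(X)$ is bounded if and only if $\{\phi\circ g\mid g\in\Gamma\}$ is bounded for each $\phi\in L$.
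\end{lemma}

\begin{proof}
The elements of a finite dimensional space have boundedly many zeros and poles, counted by degree. Conversely, a subvariety of degree $e$ is cut out set-theoretically by forms of degree $e$. So if the polar divisor of $\phi$ has degree at most~$d$, then it is dominated by the divisor of a non-zero $w\in H^0(X,\OO_X(d))$, and $\phi w$ lies in the same space. For the second assertion, let $\phi_1,\dots,\phi_N$ be affine coordinates on $X$. They generate $L$, and $g^*H$ is the class of the smallest divisor dominating the polar divisors of all the $\phi_i\circ g$.
\end{proof}

It follows that $\{\phi\circ g\mid\phi\in\Sigma,\ g\in\Gamma\}$ is bounded if $\Sigma$ and $\Gamma$ are. Hence a product of two bounded subsets of $\Bir(X)$ is bounded, and a group with a bounded subgroup of finite index is bounded.

\begin{lemma}\label{lem:cramer}
Let $k\subset F\subset L$ be a subfield, and let $V\subset L^N$ be an $F$-subspace with basis $e_1,\dots,e_r$.
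\begin{enumerate}
\item If a subset of $V$ is bounded in $L^N$, then the coordinates of its elements in the basis $(e_i)$ form a bounded subset of $F$.
\item Let $T$ be a variety and let $u_t\in L^N$ be given by $N$ rational functions on $T\times X$. If $u_t\in V$ for a Zariski dense set of $t$, then $u_t=\sum m_i(t)e_i$ with $m_i$ in the fraction field of $k(T)\otimes_kF$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the vectors in question have the form $u/w$, with $u\in W^N$ and $0\neq w\in W$, for a fixed finite dimensional $k$-space $W\subset L$. In case (2), the pair $(u,w)$ depends regularly on $t$ in a dense open set. The vectors $u,we_1,\dots,we_r$ lie in a fixed finite dimensional $F$-space. In a basis of this space they form a matrix whose entries are $k$-linear functions of $(u,w)$ with values in $F$. We have $u/w\in V$ exactly when the minors of size $r+1$ vanish, which is a Zariski closed condition on $(u,w)$. In that case, by Cramer's rule, the coordinates of $u/w$ are quotients of minors of size $r$. Both assertions follow.
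\end{proof}

\subsection{Closures of bounded groups}
We use Weil's regularization theorem \cite{Wei} in the following form, see \cite[Theorem~1.2]{Yan} and \cite{Bri}.

\begin{theorem}\label{thm:weil}
Every bounded subgroup $\Gamma<\Bir(X)$ is Zariski dense in an algebraic group $\overline\Gamma$ acting faithfully and regularly on a normal projective variety birational to~$X$. Conversely, an algebraic group acting rationally on $X$ has bounded image in $\Bir(X)$.
\end{theorem}

\begin{remark}\label{rem:orbit}
Let an algebraic group $A$ act faithfully on a variety $Y$. By noetherianity, every Zariski dense subset of $Y$ contains points $y_1,\dots,y_m$ with trivial common stabiliser. In characteristic zero, the orbit map $A\to Y^m$ at $(y_1,\dots,y_m)$ is then an immersion. Applying this to $\overline\Gamma$ shows the following. If an algebraic group $A'$ acts rationally on $X$, and a dense subgroup of $A'$ acts by elements of $\Gamma$, then the action is given by a morphism $A'\to\overline\Gamma$. In particular, $\overline\Gamma$ is canonical.
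\end{remark}

For an algebraic element $g$, we write $A_g=\overline{\langle g\rangle}$. This is a commutative group, and its neutral component $A_g^\circ$ lies in $A_{g^l}$ for all $l\neq0$. We view $\Lie A_g$ as a space of rational vector fields on $X$.

\begin{lemma}\label{lem:inv}
Let an algebraic group $A$ act rationally on $X$. Suppose that a dense subgroup of $A$ preserves a subfield $k\subset F\subset L$ and a finite dimensional $F$-space $V$ of rational tensor fields. Then $A$ preserves $F$ and $V$, and acts on them rationally. The Lie derivative along any element of $\Lie A$ also preserves $F$ and $V$.
\end{lemma}

\begin{proof}
On each component of $A$, apply Lemma~\ref{lem:cramer}(2) to the families $a\mapsto ae$, where $e$ runs over a basis of $V$ and over a finite generating set of $F$. We obtain the rationality, and that $aF\subset F$ and $aV\subset V$ for $a$ in a dense open set. Every element of $A$ is a product of two such $a$. For the last assertion, differentiate $ae$ at a general $a$ along a left-invariant vector field, and apply $a^{-1}$.
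\end{proof}

\section{Torsion groups}\label{sec:torsion}

In this section we prove Theorem~\ref{thm:torsion}. We use two known results. The first is \cite[Corollary~1.5]{PS14}, which is unconditional by \cite{Bir}.

\begin{theorem}[Prokhorov and Shramov; Birkar]\label{thm:PS}
If $L$ is a finitely generated field of characteristic zero, then the finite subgroups of $\Aut(L)$ have bounded order.
\end{theorem}

The second is that a finitely generated torsion group $G$ has at most one end, which follows from Stallings' theorem \cite{Sta}. In other words, if $A\subset G$ and the symmetric difference $A\triangle gA$ is finite for all $g\in G$, then $A$ is finite or cofinite. The same then holds for subsets of any transitive $G$-set with finite stabilisers.

The regularization by commensurated subsets in Step~2 below follows \cite{CC,Cor,LU}, and Step~3 is the argument of \cite{BL}.

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
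We use induction on the transcendence degree $n$ of $L$ over~$\Q$. The case $n=0$ is clear. By Theorem~\ref{thm:PS}, locally finite subgroups of $\Aut(L)$ are finite. So suppose for a contradiction that $G<\Aut(L)$ is an infinite finitely generated torsion group.

Choose an integral affine scheme $U$ of finite type over $\Q$ with function field $L$, and identify its points with their local rings in $L$. The translates $gU$ glue along their common points to an integral scheme $\Omega$, possibly not separated, on which $G$ acts. The \emph{dimension} of a point of $\Omega$ is the transcendence degree of its residue field. A \emph{chart} is a non-empty quasi-compact open subset of $\Omega$.

\smallskip
\emph{Step 1. Points of dimension $<n$ have finite stabilisers.}
Let $(\OO,\m)$ be such a point. By induction, its stabiliser has a finite index subgroup $K$ acting trivially on $\OO/\m$. An element of $K$ that is trivial on $\m/\m^2$ acts unipotently on each $\Q$-vector space $\OO/\m^j$. As it has finite order, it acts trivially on them, and hence on $\OO$. Thus $K$ embeds in $\GL(\m/\m^2)$. By Schur's theorem $K$ is locally finite, and so it is finite.

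\smallskip
\emph{Step 2. There is a $G$-invariant chart.}
Let $0\leq d<n$, and let $Y$ be a chart whose points of dimension $>d$ form a $G$-invariant set. For $d=n-1$ we can take $Y=U$. It suffices to construct a chart whose points of dimension $\geq d$ form an invariant set.

Let $A$ be the set of the points of dimension $d$ of $Y$. For $g\in G$, the set $Y\setminus gY$ is closed in $Y$ and has dimension at most $d$, so $A\setminus gA$ is finite. Hence all the sets $A\triangle gA$ are finite. By Step~1 and one-endedness, $A$ meets each $G$-orbit in a finite or a cofinite subset. Let $A'$ be the union of the orbits of the second kind. Since $G$ is finitely generated, all but finitely many orbits lie in $A$ or are disjoint from $A$. So $A\triangle A'$ is finite.

Add to $Y$ finitely many of its translates so as to cover $A'\setminus A$. The resulting chart has only finitely many points of dimension $d$ outside $A'$. Remove their closures. The points of dimension $>d$ have not changed, and those of dimension $d$ now form the invariant set $A'$.

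\smallskip
\emph{Step 3. Reduction modulo two primes.}
Let $Y$ be an invariant chart, with diagonal $\Delta\subset Y\times Y$. The set $\overline\Delta\setminus\Delta$ is invariant and has dimension $<n$. After removing from $Y$ the closures of its projections, we can assume that $Y$ is separated. Since $G$ is finitely generated, its action extends to an integral separated scheme of finite type over some $\Z[1/N]$ with generic fibre $Y$.

For a large prime $p$, choose a closed point $(\OO,\m)$ of this scheme with residue characteristic $p$. Its orbit is finite, so a finite index subgroup $G_p<G$ fixes it and acts trivially on the finite ring $\OO/\m^2$. Then $G_p$ acts unipotently on each finite $p$-group $\OO/\m^j$. Hence the order of each element of $G_p$ is a power of $p$. For two distinct primes $p,p'$, the finite index subgroup $G_p\cap G_{p'}$ is trivial, a contradiction.
\end{proof}

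A finitely generated subgroup of $\Bir(X)$ is defined over a finitely generated field. We thus have:

\begin{corollary}\label{cor:burnside}
In characteristic zero, every finitely generated torsion subgroup of $\Bir(X)$ is finite.
\end{corollary}

\section{Restricted products of lattices}\label{sec:lattices}

In this section we prove Theorem~\ref{thm:decent} and use it to bound semilinear actions. We need Cassels' theorem \cite{Cas}: a finitely generated domain of characteristic zero embeds in $\Z_p$ for some prime $p$.

\subsection{Infinite orbits}
As with the persistent fibres of \cite{LPU}, we look for an element that has an orbit meeting a given finite set exactly once. In place of north-south dynamics, we use elements that are $p$-adically close to the identity.

\begin{proof}[Proof of Theorem~\ref{thm:decent}]
Only finitely many orbits contain a point $q$ with $sx_q\neq x_{sq}$ for some generator $s$. Over all the other orbits the base-points are invariant. So it suffices to find a fixed-point over a single infinite orbit $O$.

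Let $\bH<\bG$ be the stabiliser of a point of $O$. Choose a finitely generated subring of $k$ over which $\bG$, $\bH$ and the image of $G$ are defined, and embed it in some $\Z_p$. Then $G$ maps to the compact $p$-adic Lie group $\bG(\Z_p)$, and $O$ embeds equivariantly in the manifold $M=(\bG/\bH)(\Q_p)$. Choose an open normal subgroup of $\bG(\Z_p)$ on which $\log$ is a chart, with inverse $\exp$, in which $\bH$ corresponds to $\Lie\bH$. Its preimage $G_1$ is normal of finite index in $G$.

For $g\in G_1$, let $\xi_g$ be the vector field on $M$ defined by $\log g$. We say that $g$ \emph{moves} $q\in O$ if $\xi_g(q)\neq0$. Otherwise $g$ fixes $q$. Since $O$ is infinite, each point of $O$ is moved by some element of $G_1$.

We claim that if $g$ and $h$ both move $q$, and $z,z'$ are fixed-points of $g,h$ respectively, then $z_q=z'_q$. Let $S\subset O$ be the finite set over which $z$ and $z'$ differ, and put $\xi=\xi_g(q)$ and $\eta=\xi_h(q)$. Choose $a,b\in\Z$ such that $\zeta=a\xi+b\eta$ satisfies
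\[
\zeta\neq0\qquad\text{and}\qquad a\xi\notin\Z_p\zeta .
\]
If $\xi$ and $\eta$ are independent, then $a=b=1$ will do. If $\eta=c\xi$, then we take $a,b$ with $0<|a+bc|<|a|$.

Let $N$ be a large power of $p$, and set $f=h^{bN}g^{aN}$ and $q_l=f^lq$. We have $\log f=N(a\log g+b\log h)+O(N^2)$. Hence, in a chart of $M$ centred at $q$, and uniformly in $l\in\Z$,
\[
q_l=lN\bigl(\zeta+O(N)\bigr),\qquad g^{aN}q_l=N\bigl(a\xi+l\zeta+O(N)\bigr).
\]
The compact set $a\xi+\Z_p\zeta$ does not contain $0$. So $q_l\neq q$ for $l\neq0$, and $g^{aN}q_l\neq q$ for all $l$. All these points are close to $q$. Therefore the $q_l$ are distinct, $q_l\notin S$ for $l\neq0$, and $g^{aN}q_l\notin S$ for all $l$. The last property gives
\[
fz_{q_l}=z'_{q_{l+1}}\qquad\text{for all }l\in\Z.
\]
Let $y$ be a fixed-point of $f$. For large $|l|$ we have $y_{q_l}=z_{q_l}=z'_{q_l}$. Starting from $l\ll0$ and applying $f$ repeatedly, we obtain $y_q=z'_q$. Starting from $l\gg0$ and applying $f^{-1}$, we obtain $y_q=z_q$. This proves the claim.

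For $q\in O$, let $w_q$ be the common $q$-coordinate of all the fixed-points of all the elements that move $q$. Since $G_1$ is normal, we have $gw_q=w_{gq}$ for all $g\in G$. Finitely many $\xi_{g_1},\dots,\xi_{g_r}$ span the same space as all the $\xi_g$, so each $q$ is moved by one of $g_1,\dots,g_r$. Hence $w_q=x_q$ for all but finitely many $q$, and $w$ is the desired fixed-point.
\end{proof}

\subsection{Finite orbits}
Let $F$ be a field with a discrete valuation $\nu\colon F^*\to\Z$. A \emph{lattice} in a finite dimensional $F$-space is the span of a basis over the valuation ring. For linear actions the next lemma is known, see \cite{Par}. The method of extremal norms comes from the theory of the joint spectral radius.

\begin{lemma}\label{lem:lattice}
Let a finitely generated group $G$ act on $F$ preserving $\nu$, and semilinearly on an $F$-space $V$ of finite dimension $r$. If each element of $G$ preserves a lattice, then $G$ preserves a lattice.
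\end{lemma}

We need a version of Levitzki's theorem on nil semigroups. Let $\gr F$ be the graded ring of $\nu$. Its non-zero homogeneous elements are invertible. So graded $\gr F$-modules have homogeneous bases, and their rank behaves like the dimension of vector spaces.

\begin{lemma}\label{lem:levitzki}
Let $W$ be a graded $\gr F$-module of finite rank. Let $\Sigma$ be a semigroup of nilpotent homogeneous maps $W\to W$, each semilinear with respect to some graded automorphism of $\gr F$. Then $\Sigma$ is strictly upper triangular in some homogeneous basis.
\end{lemma}

\begin{proof}
By passing to quotients, it suffices to show that if $W\neq0$, then $\Sigma$ kills a non-zero homogeneous vector. We use induction on the rank, and we can assume that there is $0\neq a\in\Sigma$. The semigroup $a\Sigma$ acts on $aW$, which has smaller rank. So $a\Sigma x=0$ for some homogeneous $x\neq0$. If $\Sigma x=0$, we are done. Otherwise $\Sigma x$ spans a non-zero $\Sigma$-invariant graded submodule of $\ker a\neq W$, and we apply the induction hypothesis to it.
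\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lattice}]
Let $S\ni1$ be a finite symmetric generating set of $G$, and let $\Theta=\frac1{r!}\Z$. A basis $(e_i)$ of $V$ and weights $t_i\in\Theta$ define a \emph{gauge} $\delta(\sum a_ie_i)=\max_i(t_i-\nu(a_i))$. Write $se_j=\sum_is_{ij}e_i$ and $c_{ij}=\max_{s\in S}(-\nu(s_{ij}))$. Then
\[
\mu(\delta):=\max_{s\in S,\ x\neq0}\bigl(\delta(sx)-\delta(x)\bigr)=\max_{i,j}\,(c_{ij}+t_i-t_j)
\]
is a non-negative element of $\Theta$. Choose a gauge $\delta$ for which $\mu=\mu(\delta)$ is minimal. If $\mu=0$, then $\{\delta\leq0\}$ is an invariant lattice. Suppose that $\mu>0$.

Each $s\in S$ induces a semilinear map $\bar s$ of degree $\mu$ on the graded module $W=\bigoplus_{t\in\Theta}\{\delta\leq t\}/\{\delta<t\}$, which has rank $r$. If a product $\bar s_1\cdots\bar s_m$ were not nilpotent, then for each $l$ the element $(s_1\cdots s_m)^l$ would increase the gauge of some vector by $lm\mu$. This is impossible, since $s_1\cdots s_m$ preserves a lattice. So Lemma~\ref{lem:levitzki} applies.

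Lift the resulting homogeneous basis of $W$ to a basis of $V$, which we again call $(e_i)$, and put $t_i=\delta(e_i)$. These data define the same gauge $\delta$, because the leading terms of the $e_i$ are independent over $\gr F$. We now have $c_{ij}+t_i-t_j\leq\mu$, with equality only if $i<j$. Thus the mean of the $c_{ij}$ along any cycle of indices is smaller than~$\mu$. The largest such mean $\mu'$ is attained on a cycle of length at most $r$, so $\mu'\in\Theta$ and $\mu'<\mu$. Set
\[
t'_j=\max\Bigl\{\sum_{a=1}^m(c_{i_{a-1}i_a}-\mu')\ \Big|\ m\geq0,\ i_m=j\Bigr\}.
\]
This is a well-defined element of $\Theta$, since cycles contribute at most $0$ to the sum. We have $c_{ij}+t'_i-t'_j\leq\mu'$ for all $i,j$, which contradicts the minimality of $\mu$.
\end{proof}

\subsection{Semilinear actions}

\begin{proposition}\label{prop:semilinear}
Let a finitely generated group $G$ act on $F=k(B)$ through a bounded subgroup of $\Bir(B)$, and semilinearly on an $F$-space $V$ with basis $e_1,\dots,e_r$. Let $M(g)\in\GL_r(F)$ be the matrix with columns $ge_j$. If $\{M(g^l)\mid l\in\Z\}$ is bounded for each $g\in G$, then $\{M(g)\mid g\in G\}$ is bounded.
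\end{proposition}

\begin{proof}
By Theorem~\ref{thm:weil}, we can assume that $B$ is normal and projective, and that $G$ acts on it through an algebraic group $\bG$. Let $P$ be the set of the prime divisors of $B$. For $D\in P$, let $\Lambda_D$ be the set of the lattices in $V$ for the valuation of $D$, and let $x_D$ be the lattice spanned by the $e_i$. Then $G$ acts on this family, and $gx_D=x_{gD}$ exactly when $M(g)$ and $M(g)^{-1}$ have no pole along $gD$.

We first show that each $g\in G$ fixes a point $z$ of $\bigoplus_{D\in P}(\Lambda_D,x_D)$. Only finitely many $\langle g\rangle$-orbits in $P$ need to be considered. By Lemma~\ref{lem:poles}, the number and the orders of the poles of $M(g^l)^{\pm1}$ are bounded independently of $l$. Over a finite orbit we can therefore take the lattices $z_D=\sum_{l\in\Z}g^lx_{g^{-l}D}$.

Over an infinite orbit $\{D_i=g^iD\}$, choose $j$ with $gx_{D_i}=x_{D_{i+1}}$ for all $|i|\geq j$. If $g^{2j}x_{D_{-j}}\neq x_{D_j}$, then $g^lx_{D_i}\neq x_{D_{i+l}}$ whenever $j-l\leq i\leq-j$. For large $l$ this gives too many poles. So $g^{2j}x_{D_{-j}}=x_{D_j}$, and we can take $z_{D_i}=g^{i+j}x_{D_{-j}}$.

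By Theorem~\ref{thm:decent}, the group $G$ has a fixed-point over $P_\infty$. Over all but finitely many finite $G$-orbits, the lattices $x_D$ are invariant. In each of the remaining ones choose a divisor $D$. Its stabiliser has finite index in $G$, so it is finitely generated, and it preserves a lattice in $\Lambda_D$ by Lemma~\ref{lem:lattice}. We transport this lattice along the orbit. Altogether we obtain a fixed-point $z$ of $G$ in $\bigoplus_{D\in P}(\Lambda_D,x_D)$.

There is an effective divisor $E=\sum E_DD$ with $\m_D^{E_D}z_D\subset x_D\subset\m_D^{-E_D}z_D$ for all~$D$, where $\m_D$ is the maximal ideal of the valuation ring. Hence the polar divisors of the entries of $M(g)$ are dominated by $E+gE$. The degree of $gE$ depends only on the component of $\bG$ containing the image of $g$. We conclude by Lemma~\ref{lem:poles}.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

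Let $X$ and $G$ be as in Theorem~\ref{thm:main}, with $X$ normal and projective of dimension $n\geq1$. We first change the base-field.

Choose a smooth affine open subset $U\subset X$, and a finitely generated ring $R$ over which $X$, $U$, a point of $U$ and the generators of $G$ are defined. After localising $R$, the model of $U$ is smooth over $R$ with geometrically integral fibres, and each generator restricts to an isomorphism between open subschemes meeting every fibre. Embed $R$ in some $\Z_p$. We can thus assume that $k=\C_p$, that $X$ and $G$ are defined over $\Q_p$, and that $U(\Q_p)\neq\emptyset$. The order of vanishing along the special fibre gives a $G$-invariant absolute value on $\Q_p(X)$. It extends that of $\Q_p$ and has the same value group.

For $g\in G$, let $Y_g$ be a model of $X$ on which $A_g$ acts regularly. We call $x\in X(k)$ \emph{good} if all the elements of $G$ are defined at $x$, and each point of $Gx$ lies in $U$ and in the locus where $X\dashrightarrow Y_g$ is a local isomorphism, for all $g$. This excludes countably many proper subvarieties. By Baire's theorem, good points are dense in $U(k)$ and in $U(\Q_p)$ for the $p$-adic topology. In particular, the good points of $U(\Q_p)$ are Zariski dense.

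\subsection{Logarithms}

\begin{lemma}\label{lem:log}
For each $g\in G$ there is a unique $v_g\in\Lie A_g$ such that $g^N=\exp(Nv_g)$ for all sufficiently divisible $N\in\Z$. The vector field $v_g$ is defined over $\Q_p$.
\end{lemma}

\begin{proof}
Let $\phi_1,\dots,\phi_r$ generate $\Q_p[U]$. The functions $\phi_i\circ g^l$ are quotients of elements of a fixed finite dimensional space, which we can take to be defined over~$\Q_p$ by the proof of Lemma~\ref{lem:poles}. The equation $(\phi_i\circ g^l)w=u$ is linear in $(u,w)$. So we can write $\phi_i\circ g^l=u_{il}/w_{il}$, with $u_{il},w_{il}$ in a fixed finite dimensional $\Q_p$-space $W\subset\Q_p(X)$. We normalise by $|w_{il}|=1$, so that $|u_{il}|=|\phi_i|$.

The pairs $(u_{il},w_{il})$ range in a compact set, and hence so do the $\phi_i\circ g^l$. Since $g$ is an isometry of $\Q_p(X)$, there is a sequence of positive integers $l$ along which $\phi_i\circ g^l\to\phi_i$ for all $i$. Along a subsequence, $u_{il}$ and $w_{il}$ converge in $W$. Then $g^lx\to x$ for all the good points $x$ in a dense Zariski open set. By Remark~\ref{rem:orbit}, we have $g^l\to1$ in the $p$-adic topology of $A_g(k)$.

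So for some $l>0$, the element $g^l$ lies in an open subgroup that $\log$ identifies with a ball in $\Lie A_g$. Put $v_g=\frac1l\log g^l$. Uniqueness is clear. At a good point $x\in U(\Q_p)$, the value $(v_g\phi_i)(x)$ is a limit of the numbers $(\phi_i(g^Nx)-\phi_i(x))/N\in\Q_p$. Since these points are Zariski dense, $v_g$ is defined over $\Q_p$.
\end{proof}

Let $\g$ be the $k$-span of all the $v_g$. Its elements are regular at good points. It is $G$-invariant, since $hv_g=v_{hgh^{-1}}$.

\begin{remark}\label{rem:commute}
Near a good point, the flow of $v_g$ at a sufficiently divisible time $N$ is~$g^N$. Thus a birational transformation fixing $v_g$ commutes with some $g^N$, $N\neq 0$, and hence with $A_g^\circ$. Likewise, a rational vector field commuting with $v_g$ is $A_g^\circ$-invariant.
\end{remark}

\subsection{Nilpotency}
Let $r_p=p^{-1/(p-1)}$ be the radius of convergence of the exponential series. The following lemma says that series resembling it have no meromorphic continuation to the closed disc of this radius.

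\begin{lemma}\label{lem:series}
Let $\Phi(s)=\sum_{i\geq0}c_is^i/i!$ with $|c_i|=1$ for all $i$. There are no power series $\Phi_1,\Phi_2$ converging for $|s|\leq r_p$ such that $\Phi\Phi_2=\Phi_1$ and $\Phi_2(0)\neq0$.
\end{lemma}

\begin{proof}
Substitute $s=\pi t$ with $|\pi|=r_p$. Then $\Phi=\sum b_it^i$ with $|b_i|=r_p^{\sigma(i)}$, where $\sigma(i)$ is the sum of the digits of $i$ in base $p$. By Weierstrass preparation, we can assume that $\Phi_2=1+q_1t+\dots+q_dt^d$ is a polynomial. For large $a$, the coefficient of $t^{p^a}$ in $\Phi\Phi_2$ is $b_{p^a}+\sum_{j=1}^dq_jb_{p^a-j}$. We have $\sigma(p^a)=1$, whereas $\sigma(p^a-j)\to\infty$ as $a\to\infty$, for each $j\geq1$. So this coefficient has absolute value $r_p$ for large $a$. But the coefficients of $\Phi_1$ tend to $0$.
\end{proof}

If a vector field $v$ vanishes at $x$, we write $dv_x\in\End(T_xX)$ for its linear part. The next statement is the key step. It holds because the orbits of an algebraic element near $x$ are rational functions of its orbits near $y$.

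\begin{proposition}\label{prop:nil}
Let $x,y\in U(\Q_p)$ be good points. Suppose that $v\in\g$ vanishes at $x$ and at $y$, and that $dv_y=0$. Then $dv_x$ is nilpotent.
\end{proposition}

\begin{proof}
Write $v=\sum_{i=1}^rt_iv_{g_i}$. The hypotheses are linear equations over $\Q_p$ in the~$t_i$, and the conclusion is a Zariski closed condition. So we can assume that all the $t_i$ lie in $\Z_p$. Suppose that $dv_x$ is not nilpotent, and let $\lambda\neq0$ be an eigenvalue of largest absolute value.

\smallskip
\emph{Step 1. Two polydiscs.}
Choose local coordinates $z_1,\dots,z_n\in L$ at $x$ in which $dv_x$ is triangular, with first diagonal entry $\lambda$ and with off-diagonal entries of absolute value $<|\lambda|$. Multiply all the $z_i$ by a constant of large absolute value. They then identify a small neighbourhood $\Delta_x\subset U(k)$ of $x$ with the closed unit polydisc. On $\Delta_x$, the functions of $k[U]$ and the coefficients of the $v_{g_i}$ lie in the Tate algebra $k\langle z_1,\dots,z_n\rangle$. Write $\|\cdot\|_x$ for the Gauss norm on this algebra and for the associated operator norm. Define $\Delta_y$ and $\|\cdot\|_y$ in the same way, from any local coordinates at~$y$. The rescaling preserves the linear terms of $v$ and makes the higher order terms as small as we wish. Hence we can assume that
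\begin{equation}\label{eq:norms}
\|v\|_x\leq|\lambda|,\qquad\|vz_1-\lambda z_1\|_x<|\lambda|,\qquad\|v\|_y<|\lambda|.
\end{equation}
From now on we use only \eqref{eq:norms}. These conditions are open in the $t_i$, so we can replace the $t_i$ by nearby integers.

\smallskip
\emph{Step 2. An element of $G$ approximating the flow.}
Let $N$ be sufficiently divisible, and in particular $p$-adically small. Consider
\[
g=g_1^{Nt_1}\cdots g_r^{Nt_r}\in G.
\]
By Lemma~\ref{lem:log}, each factor preserves both polydiscs, and on each of them it has the form $z\mapsto z+Nt_iv_{g_i}(z)+O(N^2)$ in the Gauss norm. By Taylor's formula, the operator $g^*\colon\phi\mapsto\phi\circ g$ equals $1+Nv+O(N^2)$ on both Tate algebras. Put $\varepsilon=N\lambda$ and
\[
\theta=\varepsilon^{-1}\log g^*=\lambda^{-1}v+O(N).
\]
Fix $N$ with $|N|$ so small that $|\varepsilon|<r_p$, $g^*=\exp(\varepsilon\theta)$, and
\[
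\|\theta\|_x\leq1,\qquad\|\theta z_1-z_1\|_x<1,\qquad\|\theta\|_y<1.
\]
For a point $a$ of either polydisc, and $\phi$ in its Tate algebra, we have
\[
\phi(g^la)=\Phi_{\phi,a}(l\varepsilon)\quad\text{for all }l\in\Z,\qquad\text{where }\ \Phi_{\phi,a}(s)=\sum_{i\geq0}(\theta^i\phi)(a)\frac{s^i}{i!}.
\]
For $a\in\Delta_y$, these series converge for $|s|\leq r_p$, since $\|\theta\|_y<1$. On the other hand, fix a good point $a\in\Delta_x$ with $|z_1(a)|=1$. Since $\|\theta^iz_1-z_1\|_x<1$ for all $i$, the series $\Phi=\Phi_{z_1,a}$ is as in Lemma~\ref{lem:series}.

\smallskip
\emph{Step 3. Algebraicity of $g$.}
By Remark~\ref{rem:orbit}, there is a tuple $b=(b_1,\dots,b_m)$ of good points of $\Delta_y$ at which the orbit map of $A_g$ is an immersion. So the local ring of $U^m$ at $b$ surjects onto the local ring of $A_g$ at $1$. The latter contains the function $\alpha\mapsto z_1(\alpha a)$. Hence there are $\Psi_1,\Psi_2\in k[U]^{\otimes m}$ with $\Psi_2(b)\neq0$ and
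\[
z_1(\alpha a)\,\Psi_2(\alpha b)=\Psi_1(\alpha b)
\]
for all $\alpha$ in a neighbourhood of $1$ in $A_g$. By Lemma~\ref{lem:log}, this applies to $\alpha=g^l$ for all sufficiently divisible $l$.

By Step~2, we have $\Psi_j(g^lb)=\Phi_j(l\varepsilon)$ for power series $\Phi_1,\Phi_2$ converging for $|s|\leq r_p$, and $\Phi_2(0)\neq0$. The series $\Phi\Phi_2-\Phi_1$ has zeros accumulating at $0$, so it vanishes identically. This contradicts Lemma~\ref{lem:series}.
\end{proof}

\subsection{An invariant fibration}
Let $\DD=\operatorname{Der}_k(L)$ be the $L$-space of rational vector fields.

\begin{proposition}\label{prop:fibration}
There is a $G$-invariant subfield $k\subset F\subset L$ of transcendence degree $<n$ such that the $F$-span of $\g$ in $\DD$ is finite dimensional over $F$.
\end{proposition}

\begin{proof}
Let $J$ be the $L$-space of the rational sections of the bundle of $1$-jets of vector fields. There is a $G$-equivariant exact sequence
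\[
0\to\End_L(\DD)\to J\to\DD\to0,
\]
and a $G$-equivariant $k$-linear map $j\colon\DD\to J$. In coordinates given by a transcendence basis of $L$, we have $jv=(v,dv)$, where $dv$ is the Jacobian matrix. Note that $j(\phi v)=\phi\,jv+v\otimes d\phi$.

As $\mathfrak a$ ranges over the $k$-subspaces of finite codimension in $\g$, the $L$-spans of $j\mathfrak a$ form a downward directed family of subspaces of $J$. Since $J$ is finite dimensional, this family has a smallest member $J_0$, which is $G$-invariant. Put
\[
\mathfrak h=\{v\in\g\mid jv\in J_0\},\qquad I=J_0\cap\End_L(\DD).
\]
Both are $G$-invariant, and $\mathfrak h$ has finite codimension in $\g$.

We claim that every $u\in I$ is nilpotent. Fix a good point $y\in U(\Q_p)$. The space $\mathfrak a$ of the $v\in\g$ with $v(y)=0$ and $dv_y=0$ has finite codimension. Hence $u=\sum\phi_i\,jv_i$ with $\phi_i\in L$ and $v_i\in\mathfrak a$. Let $x\in U(\Q_p)$ be a good point at which the $\phi_i$ are regular. Then $v=\sum\phi_i(x)v_i\in\mathfrak a$ vanishes at $x$, and $dv_x=u(x)$. By Proposition~\ref{prop:nil}, $u(x)$ is nilpotent. Such points $x$ are Zariski dense, which proves the claim.

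Next we show that $I$ is a Lie algebra. By Lemma~\ref{lem:inv}, it is preserved by the Lie derivative $\mathcal L_v$ along each $v\in\g$. In coordinates, $\mathcal L_vu=v(u)+[u,dv]$, where $v$ acts on the entries of $u$. Let $u,u'\in I$, and write $u'=\sum\phi_i\,jv_i$ with $v_i\in\g$. This means that $\sum\phi_iv_i=0$ and $\sum\phi_i\,dv_i=u'$. Therefore $[u,u']=\sum\phi_i\mathcal L_{v_i}u\in I$.

By Engel's theorem, there is a non-zero $\xi\in\DD$ with $I\xi=0$. Choose an $L$-basis $e_1,\dots,e_r\in\mathfrak h$ of the $L$-span of $\mathfrak h$. Let $F$ be the field generated over $k$ by the coordinates of all the elements of $\mathfrak h$ in this basis. Any other basis chosen in $\mathfrak h$ differs from $(e_i)$ by a matrix in $\GL_r(F)$. So $F$ does not depend on the basis, and it is $G$-invariant. The $F$-span of $\mathfrak h$ has dimension $r$, so that of $\g$ is finite dimensional.

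Finally, for $v=\sum\phi_ie_i\in\mathfrak h$ we have
\[
\sum e_i\otimes d\phi_i=jv-\sum\phi_i\,je_i\in I.
\]
Applying this endomorphism to $\xi$ gives $\xi(\phi_i)=0$ for all $i$. Thus the non-zero derivation $\xi$ vanishes on $F$, and so $L$ is not algebraic over $F$.
\end{proof}

\subsection{Central extensions}
We need two more lemmas. The first is a birational version of a theorem of Kraft and Zaidenberg \cite{KZ} on affine varieties.

\begin{lemma}\label{lem:lie}
Let $A_1,\dots,A_r$ be connected algebraic groups acting faithfully and rationally on $X$. If their Lie algebras lie in a finite dimensional Lie algebra $\mathfrak k\subset\DD$ over $k$, then they generate a bounded group $H$.
\end{lemma}

\begin{proof}
For small $u\in\Lie A_i$, Taylor's formula shows that $\exp(u)$ acts on $\mathfrak k$ by $e^{-\operatorname{ad}u}$. By Lemma~\ref{lem:inv} with $F=k$, the group $H$ preserves $\mathfrak k$.

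Let $R_m\subset X^m\times X^m$ be the closure of the union of the graphs of the elements of $H$, acting diagonally on $X^m$. For $l\geq1$, consider the rational map
\[
(A_1\times\dots\times A_r)^l\times X^m\dashrightarrow X^m\times X^m,\qquad(a,x)\mapsto(x,hx),
\]
where $h$ is the product of the entries of $a$. Since $\mathfrak k$ is $H$-invariant, each derivative of $hx$ with respect to $a$ is the value at $hx$ of an element of $\mathfrak k$, acting diagonally. So the closure of the image has dimension at most $mn+\dim\mathfrak k$. These closures are irreducible and increase with $l$, so they stabilise at $R_m$. Thus $R_m$ is irreducible, and $mn\leq\dim R_m\leq mn+\dim\mathfrak k$.

Choose $m$ with $\dim R_{m+1}\leq\dim R_m+n$. Over a dense open subset $O\subset R_m$, the projection $R_{m+1}\to R_m$ is flat, with fibres of dimension at most $n$ and of constant degree in $X\times X$. If the graph of $h\in H$ in $X^m\times X^m$ meets $O$, then the graph of $h$ in $X\times X$ is a component of one of these fibres. So these $h$ and their inverses form a bounded set.

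Now let $h\in H$ be arbitrary. Then $\mathrm{id}\times h$ induces a birational transformation of~$R_m$. Hence there are $h'\in H$ and $x\in X^m$ such that both $(x,h'x)$ and $(x,hh'x)$ lie in $O$. So $h=(hh')h'^{-1}$ lies in a fixed bounded set.
\end{proof}

\begin{lemma}\label{lem:central}
Let $C<\Bir(X)$ be a finitely generated group of algebraic elements, each of which has a positive power in the centre of $C$. Then $C$ is bounded.
\end{lemma}

\begin{proof}
The groups $A_c^\circ$, for $c\in C$, commute with $C$, and hence with each other. So a product $A$ of finitely many of them is a connected commutative algebraic group, and its field of invariants $L^A$ is algebraically closed in $L$. Choose $A$ for which $L^A$ has the least transcendence degree. Then every $A_c^\circ$ acts trivially on $L^A$. So $C$ acts on $L^A$ as a torsion group. By Corollary~\ref{cor:burnside}, the kernel $C'$ of this action has finite index.

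Pass to a model on which $A$ acts regularly. By Rosenlicht's theorem \cite{Ros}, the field $L^A$ separates the $A$-orbits in a dense open set. Hence, for $c,c'\in C'$ and a general point $x$, there are $a,a'\in A$ with $cx=ax$ and $c'x=a'x$. Then $cc'x=a'ax=aa'x=c'cx$. So $C'$ is abelian. Being generated by finitely many commuting algebraic elements, it is bounded, and hence so is $C$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on $n$, over all fields of characteristic zero. The case $n=0$ is trivial. For $n\geq1$ we keep the set-up of this section. Let $F$ be given by Proposition~\ref{prop:fibration}, and let $V\subset\DD$ be the $F$-span of $\g$.

By Lemma~\ref{lem:cramer}(1), each element of $G$ acts on $F$ as an algebraic element. By the induction hypothesis, $G$ acts on $F$ through a bounded group. For $g\in G$ and $e\in V$, the set $\{g^le\mid l\in\Z\}$ is bounded in $\DD$, since $(g^le)(\phi)=g^l(e(g^{-l}\phi))$. By Lemma~\ref{lem:cramer}(1) again, Proposition~\ref{prop:semilinear} applies to $V$. Let $Z$ be a variety whose function field is the fraction field of $\operatorname{Sym}_FV$. We have shown that the image of $G$ in $\Bir(Z)$ is bounded. Let $\bG$ be its closure.

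Each $f\in\Bir(X)$ preserving $F$ and $V$ induces an element $\rho(f)\in\Bir(Z)$. Similarly, each $u\in\DD$ with $u(F)\subset F$ and $[u,V]\subset V$ induces a derivation $d\rho(u)$ of~$k(Z)$. By Lemma~\ref{lem:inv} and Remark~\ref{rem:orbit}, the homomorphism $\rho$ restricts to a morphism $A_g\to\bG$ for each $g\in G$. Hence $d\rho$ maps the Lie algebra $\mathfrak l$ generated by all the $\Lie A_g$ into $\Lie\bG$.

Since $V$ contains all the $v_g$, Remark~\ref{rem:commute} shows that $\ker\rho$ commutes with all the~$A_g^\circ$, and that $\mathfrak l\cap\ker d\rho$ is central in $\mathfrak l$. So the centre of $\mathfrak l$ has finite codimension. Therefore $[\mathfrak l,\mathfrak l]$ is finite dimensional, and so is every finitely generated subalgebra of $\mathfrak l$.

The connected groups $\rho(A_g^\circ)$ generate a closed normal subgroup $\bH$ of $\bG$, and finitely many of them, say for $g_1,\dots,g_r$, suffice to generate it. By Lemma~\ref{lem:lie}, the group $H=\langle A_{g_1}^\circ,\dots,A_{g_r}^\circ\rangle$ is bounded, and $\rho(H)=\bH$. The image of $G$ in $\bG/\bH$ is a finitely generated torsion group. A finite index subgroup of it acts faithfully by translations on the neutral component, so it is finite by Corollary~\ref{cor:burnside}. Thus $G'=G\cap\rho^{-1}(\bH)$ has finite index in $G$.

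Write each element $s$ of a finite generating set of $G'$ as $s=h_sc_s$, with $h_s\in H$ and $c_s\in\ker\rho$. Let $C$ be the group generated by the $c_s$. Since $C$ commutes with~$H$, we have $G'\subset HC$, and for each $c\in C$ there is $h\in H$ with $g=hc\in G'$. Then $c^l=h^{-l}g^l$ for all $l\in\Z$. So $c$ is algebraic, and for some $l>0$ the element $c^l$ lies in $HA_g^\circ$, which commutes with $C$. By Lemma~\ref{lem:central}, the group $C$ is bounded. Hence $G'\subset HC$ is bounded, and so is $G$.
\end{proof}

\section{Proofs of Corollaries~\ref{cor:reg} and~\ref{cor:JS}}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:reg}]
Part (1) follows from Theorems~\ref{thm:main} and~\ref{thm:weil}. In part (2), locally finite automorphisms are algebraic by Lemma~\ref{lem:poles}, so $G$ is bounded. Let $\phi\in k[X]$. On the normalisation of a projective closure of $X$, the functions $\phi\circ g$ have poles only along the boundary, and of bounded order. So they span a finite dimensional space. Thus $k[X]$ is generated by a finite dimensional $G$-invariant space~$W$. The Zariski closure of $G$ in $\GL(W^*)$ preserves $X\subset W^*$, and it is the desired group.
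\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:JS}]
By \cite[Theorem~1.8]{PS16} and \cite{Bir}, there is $J(n)$ such that the assertion holds for all finite subgroups. Let $G<\Cr_n(k)$ be a torsion group. By Corollary~\ref{cor:burnside}, it is the directed union of its finite subgroups $K$. For each $K$, the normal abelian subgroups of index at most $J(n)$ form a non-empty finite set, and these sets form an inverse system under intersection with smaller $K$. The inverse limit is therefore non-empty. The union of a compatible family is a normal abelian subgroup of $G$ of index at most $J(n)$.
\end{proof}

\begin{thebibliography}{LPU24}

\bibitem[BL83]{BL} H.~Bass and A.~Lubotzky, \emph{Automorphisms of groups and of schemes of finite type}, Israel J. Math. \textbf{44} (1983), 1--22.

\bibitem[Bel26]{Bel} M.~A. Belabbas, \emph{Rigidity for Lie algebras of locally finite derivations}, arXiv:2608.12567.

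\bibitem[Bir21]{Bir} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021), 347--405.

\bibitem[Bri22]{Bri} M.~Brion, \emph{On models of algebraic group actions}, arXiv:2202.04352.

\bibitem[Can11]{Can} S.~Cantat, \emph{Sur les groupes de transformations birationnelles des surfaces}, Ann. of Math. \textbf{174} (2011), 299--340.

\bibitem[CC19]{CC} S.~Cantat and Y.~de Cornulier, \emph{Commensurating actions of birational groups and groups of pseudo-automorphisms}, J. \'Ec. polytech. Math. \textbf{6} (2019), 767--809.

\bibitem[CX18]{CX} S.~Cantat and J.~Xie, \emph{Algebraic actions of discrete groups: the $p$-adic method}, Acta Math. \textbf{220} (2018), 239--295.

\bibitem[Cas76]{Cas} J.~W.~S. Cassels, \emph{An embedding theorem for fields}, Bull. Austral. Math. Soc. \textbf{14} (1976), 193--198.

\bibitem[Cor20]{Cor} Y.~Cornulier, \emph{Regularization of birational actions of FW groups}, Confluentes Math. \textbf{12} (2020).

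\bibitem[Fav10]{Fav} C.~Favre, \emph{Le groupe de Cremona et ses sous-groupes de type fini}, S\'eminaire Bourbaki, Exp.~998, Ast\'erisque \textbf{332} (2010), 11--43.

\bibitem[KZ22]{KZ} H.~Kraft and M.~Zaidenberg, \emph{Algebraically generated groups and their Lie algebras}, arXiv:2203.11356.

\bibitem[LPU24]{LPU} A.~Lonjou, P.~Przytycki, and C.~Urech, \emph{Finitely generated subgroups of algebraic elements of plane Cremona groups are bounded}, J. \'Ec. polytech. Math. \textbf{11} (2024), 1011--1028.

\bibitem[LU21]{LU} A.~Lonjou and C.~Urech, \emph{Actions of Cremona groups on CAT(0) cube complexes}, Duke Math. J. \textbf{170} (2021), 3703--3743.

\bibitem[Par03]{Par} A.~Parreau, \emph{Sous-groupes elliptiques de groupes lin\'eaires sur un corps valu\'e}, J. Lie Theory \textbf{13} (2003), 271--278.

\bibitem[PR22]{PR} A.~Perepechko and A.~Regeta, \emph{Automorphism groups of affine varieties consisting of algebraic elements}, arXiv:2203.08950.

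\bibitem[PS14]{PS14} Yu.~Prokhorov and C.~Shramov, \emph{Jordan property for groups of birational selfmaps}, Compos. Math. \textbf{150} (2014), 2054--2072.

\bibitem[PS16]{PS16} Yu.~Prokhorov and C.~Shramov, \emph{Jordan property for Cremona groups}, Amer. J. Math. \textbf{138} (2016), 403--418.

\bibitem[Ros56]{Ros} M.~Rosenlicht, \emph{Some basic theorems on algebraic groups}, Amer. J. Math. \textbf{78} (1956), 401--443.

\bibitem[Sta71]{Sta} J.~Stallings, \emph{Group theory and three-dimensional manifolds}, Yale University Press, 1971.

\bibitem[Wei55]{Wei} A.~Weil, \emph{On algebraic groups of transformations}, Amer. J. Math. \textbf{77} (1955), 355--391.

\bibitem[Yan24]{Yan} S.~Yang, \emph{A regularization theorem for bounded-degree self-maps}, arXiv:2403.07394.

\end{thebibliography}

\end{document}
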